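\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{geometry}
\usepackage{enumitem}
\usepackage[colorlinks=true,citecolor=red,linkcolor=blue]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\La}{\Lambda}
\newcommand{\ii}{\mathrm i}
\newcommand{\one}{\mathbf 1}
\newcommand{\cH}{\mathcal H}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\im}{\operatorname{Im}}
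\newcommand{\re}{\operatorname{Re}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\TV}{\operatorname{TV}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\dbl}[1]{[\![#1]\!]}

\title[Metal--insulator transition with power-law hopping]{A metal--insulator transition for monotone quasi-periodic operators with power-law hopping}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that quasi-periodic operators on $\Z^d$, $d\ge1$, with bounded
Lipschitz monotone potentials and typical power-law hopping of exponent
$d<r<3d/2$ have a metallic phase. For all sufficiently strong hopping,
the spectrum is purely absolutely continuous at every phase, with H\"older
continuous spectral densities. Together with the localization theorem of
Cao, Shi and Wang, this gives a metal--insulator transition, even in
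dimension one. The delocalization theorem holds for every sampling function
of bounded variation, including the Fibonacci potential. The proof is a
multiscale analysis of the Aubry dual operator, whose hopping has the
critical decay $1/|m|$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The model}\label{sec:model}
For $d\ge1$, consider the operators on $\ell^2(\Z^d)$ given by
\begin{equation}\label{eq:model}
 (\cH(\theta)u)(n)=f(\theta+n\cdot\om)u(n)+\eps\sum_{k\in\Z^d}\phi(k)u(n-k),
 \qquad \theta,\eps\in\R .
\end{equation}
We write $o$ for the origin, $|k|=\max_j|k_j|$ and $\br k=1+|k|$.
The distances to $\Z$ and to $\Z^d$ are denoted by $\|\cdot\|_\T$ and
$\|\cdot\|_{\T^d}$.

The frequency $\om\in\R^d$ is required to satisfy
\begin{equation}\label{eq:dc}
 \inf_{k\ne o}\br k^{\tau}\|k\cdot\om\|_\T>0\qquad\text{for every }\tau>d .
\end{equation}
This holds for almost every $\om$ and, when $d=1$, for the golden mean.

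The sampling function $f:\R\to\R$ is $1$-periodic and has finite total
variation $\TV(f)$ over a period. One example is a bounded
\emph{Lipschitz monotone} function, that is, a bounded $f$ with
\begin{equation}\label{eq:monotone}
 \inf_{0\le\theta<\theta'<1}\frac{f(\theta')-f(\theta)}{\theta'-\theta}>0,
\end{equation}
such as the sawtooth $\theta-\lfloor\theta\rfloor$. Another is the indicator
of an arc, which produces Sturmian and cut-and-project potentials.

The hopping is
\begin{equation}\label{eq:hopping}
 \phi(o)=0,\qquad \phi(k)=\phi_0(k)+\sigma g_k\br k^{-r}\quad(k\ne o).
\end{equation}
Here $\sigma>0$, and $\phi_0$ is any fixed sequence with
$\phi_0(-k)=\overline{\phi_0(k)}$ and $\sup_k\br k^{r_0}|\phi_0(k)|<\infty$
for some $r_0>d$. The $g_k$ are standard complex Gaussian variables,
independent apart from the relation $g_{-k}=\overline{g_k}$.
For instance, $\phi$ may be the nearest-neighbor hopping plus an arbitrarily
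small power-law tail. The variables $g_k$ only select a typical hopping.
Every realization is translation invariant, and $\cH(\theta)$ remains
quasi-periodic.

\subsection{Motivation}
For monotone potentials and Diophantine frequencies, localization is very
robust. The Maryland model is localized at all couplings in every dimension
(\cite{FP}). Jitomirskaya and Kachkovskiy (\cite{JK19,JK24}) proved
all-coupling localization for Lipschitz monotone potentials on the
nearest-neighbor chain. For general monotone $f$ with $d\ge2$ or with
long-range hopping, localization has been proved for small $\eps$
(\cite{BLS,CSZ,KPS,Cao}). The most recent result is due to Cao, Shi and Wang.

\begin{theorem}[{\cite[Theorem~1.1]{CSW}}]\label{thm:csw}
Let $r'>\tau>d$. Suppose that $f$ is Lipschitz monotone,
$\inf_{k\ne o}\br k^\tau\|k\cdot\om\|_\T>0$, $\phi(o)=0$,
$\phi(-k)=\overline{\phi(k)}$ and $\sup_k\br k^{r'}|\phi(k)|<\infty$.
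For all sufficiently small $|\eps|$, the operator $\cH(\theta)$ has pure point
spectrum and polynomial dynamical localization at every phase where it is
defined.
\end{theorem}

We ask whether the smallness of $\eps$ is a limitation of the method, or
whether a metallic phase exists. There is a reason to doubt the latter.
A bounded monotone function must jump once it is extended periodically, and
on the nearest-neighbor chain a jump excludes absolutely continuous spectrum
at every coupling (\cite{DK}). We show that the metallic phase exists
nevertheless.

\subsection{Main results}

\begin{theorem}\label{thm:main}
Let $d\ge1$ and $d<r<3d/2$. Let $\om$ satisfy \eqref{eq:dc}, let $f$ have
bounded variation, and let $\phi$ be given by \eqref{eq:hopping}.
For almost every $(g_k)$ there is $\eps_1<\infty$ such that, for all
$|\eps|\ge\eps_1$ and all $\theta\in\R$, the spectrum of $\cH(\theta)$ is
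purely absolutely continuous.

Moreover, the spectral measure of each lattice site has a bounded
$\alpha$-H\"older continuous density, where $\alpha=\alpha(d,r)>0$.
The bounds are uniform in the site and in $\theta$.
\end{theorem}

\begin{corollary}[Metal--insulator transition]\label{cor:transition}
In the setting of Theorem~\ref{thm:main}, let $f$ be bounded and Lipschitz
monotone. For almost every $(g_k)$ there are $0<\eps_0\le\eps_1<\infty$ such
that, for every $\theta$, the spectrum of $\cH(\theta)$ is pure point if
$|\eps|<\eps_0$ and purely absolutely continuous if $|\eps|\ge\eps_1$.
\end{corollary}

\begin{remark}
Fix $d<r_0<3d/2$ and consider the hoppings allowed in Theorem~\ref{thm:csw}
with $r'=r_0$, normed by $\sup_k\br k^{r_0}|\phi(k)|$. Taking
$r\in(r_0,3d/2)$ and $\sigma$ small, we see that the transition occurs for a
dense set of them. Thus the smallness of $\eps$ cannot be removed from
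Theorem~\ref{thm:csw} in any dimension.
\end{remark}

\begin{remark}
Since the densities are continuous, the spectrum in Theorem~\ref{thm:main} is
the closure of its interior. On the nearest-neighbor chain, the sawtooth and
Fibonacci potentials have Cantor spectrum at every coupling (\cite{JS,BIST}).
\end{remark}

\begin{remark}
For $d=1$ and $r>3/2$, Theorem~\ref{thm:main} is false as stated. Indeed,
take $\phi_0=0$ and $f=0$. The Fourier transform of $\phi$ is then almost
surely $C^1$, so the spectral measure cannot have a bounded density at the
edge of the spectrum. We do not decide whether some absolutely continuous
spectrum survives when $r\ge3d/2$ and $f$ jumps. We also make no claim about
intermediate $\eps$, about unbounded $f$, or about any individual hopping,
such as $|k|^{-r}$ or the Laplacian. The hopping \eqref{eq:hopping} is
complex, and we do not treat its real symmetric analogue.
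\end{remark}

\subsection{Related work}
Absolutely continuous spectrum for quasi-periodic operators is usually
obtained by constructing Bloch waves, either by KAM methods (\cite{Eli}) or
from localization of the Aubry dual operator (\cite{GJLS,Jit,Bou}).
These arguments use the regularity of $f$. If $f$ jumps, the dual hopping
decays only like $1/|m|$. Levitov (\cite{Lev}) argued that such hopping
creates resonances at all scales and prevents localization at any coupling.
The dual states are then expected to be multifractal; see \cite{FKW} for a
mathematical study of the associated recursion.

The range $d<r<3d/2$ also occurs for independent random potentials with
hopping $|k|^{-r}$, where extended states at a band edge were predicted in
\cite{RMS}. For $d=1$ and $r>3/2$, Jiang and Shi (\cite{JiS}) proved
localization for that model at every disorder.

Several of our tools are borrowed. Chulaevsky and Sodin (\cite{CS}) used a
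stationary Gaussian process as a sampling function, with lower bounds on its
conditional variances, to prove localization. Such bounds go back to the
theory of local times (\cite{Pitt}). We also use Lloyd's formula for Cauchy
averages (\cite{Llo}), Kolmogorov's inequality as it appears in the fractional
moment method (\cite{AM,AENSS}), and a probability recursion modeled on that of
von Dreifus and Klein (\cite{vDK}). Resolvent martingales in which the
imaginary part of the energy is exchanged for randomness were used for random
matrices by von Soosten and Warzel (\cite{vSW}).

\subsection{Main ideas and new ingredients of the proof}
With $\lambda=1/\eps$, the dual of $\lambda\cH$ acts on $\ell^2(\Z)$. Its
potential is $V(x+m\om)$, where $V$ is the Fourier transform of $\phi$, and
its hopping is $O(\lambda/|m|)$. We do not try to localize it. We bound its
resolvent at $E+\ii\eta$ between wave packets slightly longer than $1/\eta$,
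uniformly as $\eta\to0$.

\smallskip\noindent
\textbf{1. Shifting the energy by changing few sites.}
On $N$ consecutive sites, $V(x+m\om)$ contains independent noise of size about
$N^{1/2-r/d}$. This exceeds the level spacing $1/N$ exactly when $r<3d/2$.
The noise is too weak to hide a shift of the whole potential. However, if the
dual states near $E$ are carried by few sites, it suffices to shift those
sites, and this hardly changes the Gaussian measure
(Lemmas~\ref{lem:few} and~\ref{lem:cm}). We can then compare the resolvent at
different energies.

\smallskip\noindent
\textbf{2. A martingale for the critical hopping.}
We must show that the number of sites carrying a state grows more slowly than
a small power of $1/\eta$. Around a given site, we replace the imaginary part
of the energy by Cauchy shifts, one scale at a time. A Lyapunov function for
this martingale grows by a fixed factor at each step, however large the ratio
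of the scales (Lemma~\ref{lem:martingale}). No resonance has to be located or
excluded.

\smallskip\noindent
\textbf{3. Two bounds at each resolution.}
Gluing resolvents on overlapping intervals costs a constant factor, and these
factors must not accumulate. We propagate a rough bound on short intervals and
a bound with summable increments on longer ones. The second bound restores the
constant in the first (Proposition~\ref{prop:rough}). The first gives the
concentration needed for the second (Proposition~\ref{prop:increment}).

\subsection{Outline of this paper}
Section~\ref{sec:prelim} introduces the dual operator and the deterministic
estimates. Section~\ref{sec:initial} studies the Gaussian function $V$ and the
first scales. The inductive hypotheses are stated in Section~\ref{sec:hyp} and
propagated in Section~\ref{sec:step}. Section~\ref{sec:deloc} deduces the main
results. The lemmas of Section~\ref{sec:prelim} are proved in
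Appendices~\ref{app:weights} and~\ref{app:resolvent}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
\begin{enumerate}[label=\arabic*.,leftmargin=*,itemsep=\smallskipamount]
\item \textbf{Constants.}
In this section and in the appendices, $C$ and $c$ are positive absolute
constants. Norms without a subscript are $\ell^2$ norms or operator norms,
$\|\cdot\|_\HS$ is the Hilbert--Schmidt norm, and $\im A=(A-A^*)/2\ii$.

\item \textbf{Windows and covers.}
A \emph{window} is a finite interval $\La\subset\Z$, and $|\La|$ is its
cardinality. Operators on $\ell^2(\La)$ are extended by zero.
For an integer $4\le\ell\le|\La|$, the \emph{$\ell$-cover} of $\La$ consists
of the windows of length $\ell$ in $\La$ that start at a point of
$\min\La+\lceil\ell/2\rceil\Z$, together with the last $\ell$ points of $\La$.
It has between $|\La|/\ell$ and $3|\La|/\ell$ members. They fall into three
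classes of pairwise disjoint windows. Every subset of $\La$ of diameter at most
$\ell/4$ lies in a member.

\item \textbf{Two representations.}
We identify $u\in\ell^2(\Z)$ with
$\widehat u(\theta)=\sum_mu(m)e^{2\pi\ii m\theta}\in L^2(\T)$.
A function of $m$ acts by multiplying $u$, and a function of $\theta$ acts by
multiplying $\widehat u$. In particular, $f$ denotes a convolution operator on
$\ell^2(\Z)$. The standard basis is $(e_m)$, and
$\psi_\theta(m)=e^{-2\pi\ii m\theta}$, so that
$\widehat u(\theta)=\br{\psi_\theta,u}$ for finitely supported $u$.
\end{enumerate}

\subsection{The dual operator}\label{sec:dual}
Rescaling $\eps$, we assume $\sup|f|+\TV(f)\le1$. We also replace $\phi(o)=0$
by $\sigma g_o$, where $g_o$ is an independent standard real Gaussian variable.
This only adds a constant to $\cH(\theta)$. Put $\lambda=1/\eps$ and
\[
 V(x)=\sum_{k\in\Z^d}\phi(k)e^{-2\pi\ii k\cdot x},\qquad
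 v_x(m)=V(x+m\om),\qquad x\in\T^d,\ m\in\Z .
\]
For a bounded real sequence $v$, a window $\La$ and $\im z>0$, let
\[
 H(v)=v+\lambda f,\qquad H_\La(v)=\one_\La H(v)\one_\La,\qquad
 G_\La(v;z)=(H_\La(v)-z)^{-1}\ \text{ on }\ell^2(\La).
\]
The Aubry transform
$\Psi(\theta,n)\mapsto\sum_n\Psi(\theta-n\cdot\om,n)e^{-2\pi\ii n\cdot x}$ is
unitary from $L^2(\T\times\Z^d)$ to $L^2(\T\times\T^d)$. For any bounded $F$,
it turns multiplication by $F(\theta+n\cdot\om)$ into multiplication by
$F(\theta)$. It turns convolution with $\phi$ into multiplication of the $m$-th
Fourier coefficient in $\theta$ by $V(x+m\om)$. Hence
\begin{equation}\label{eq:duality}
 \int_\T^\oplus\lambda\cH(\theta)\,d\theta\ \cong\ \int_{\T^d}^\oplus H(v_x)\,dx .
\end{equation}

\subsection{Weighted norms}
A \emph{marking} is a pair $(\theta_1,\theta_2)\in\T^2$. Given a marking, let
$\mu$ be the sum of Lebesgue measure on $\T$, the variation measure $|df|$, and
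unit masses at $\theta_1$ and $\theta_2$. Its mass is at most $4$.
For $\ell\ge2$, define
\[
 k_\ell(\theta)=\frac{\ell}{(1+\ell\|\theta\|_\T)^{2}},\qquad
 b_\ell=\mu*k_\ell,\qquad
 \|u\|_\ell=\|b_\ell^{1/2}u\|,\qquad
 [A]_\ell=\frac1\ell\,\|b_\ell^{1/2}Ab_\ell^{1/2}\|.
\]
Let $\dbl A_\ell$ be the supremum of $[A]_\ell$ over all markings.
Thus $[A]_\ell$ tests $A$ against wave packets of length $\ell$, with most
weight at the marks and at the jumps of $f$. Directly from the definitions,
for $L\ge\ell$,
\begin{equation}\label{eq:mono}
 1\le b_\ell\le4\ell,\qquad \int_\T b_\ell\le8,\qquad
 b_L\le\frac L\ell\,b_\ell,\qquad [A]_L\le[A]_\ell\le4\|A\| .
\end{equation}
Let $G=G_\La(v;E+\ii\eta)$. Since $\im G=\eta GG^*=\eta G^*G$,
\begin{equation}\label{eq:ward}
 \|b_\ell^{1/2}G\|^2=\|b_\ell^{1/2}G^*\|^2\le\ell[G]_\ell/\eta .
\end{equation}
If $G'=G_\La(v+w;E+\ii\eta)$, then
\begin{equation}\label{eq:resolvent}
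 G'=G-G'wG=G-GwG'=G-GwG+GwG'wG .
\end{equation}
When $\|w\|_\infty\le\eta$, \eqref{eq:ward} and \eqref{eq:resolvent} give
\begin{equation}\label{eq:stable}
 [G']_\ell\le3[G]_\ell,\qquad
 \|G'e_m\|_\ell\le\bigl(1+(3\ell\eta[G]_\ell)^{1/2}\bigr)\|Ge_m\|_\ell .
\end{equation}

\begin{lemma}\label{lem:local}
If $u$ is supported in a window of length at most $5\ell$, and $L\ge\ell$, then
\begin{equation}\label{eq:local}
 \|u\|_L+|\widehat u(\theta_1)|+|\widehat u(\theta_2)|\le C\|u\|_\ell .
\end{equation}
If $A$ acts on $\ell^2(\La)$ and $|\La|=\ell$, then
\begin{equation}\label{eq:entries}
 \ell^{-1}|\br{\psi_{\theta_1},A\psi_{\theta_2}}|\le C[A]_\ell,\qquad
 \dbl A_\ell\le8\ell^{-1}\sup_{\theta,\theta'}|\br{\psi_\theta,A\psi_{\theta'}}| .
\end{equation}
\end{lemma}

Fix two smooth profiles $\R\to[0,1]$. The \emph{narrow} one is supported in
$[-\frac18,\frac18]$ and equals $1$ at $0$. The \emph{wide} one is supported
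in $[-2,2]$ and equals $1$ on $[-1,1]$. A \emph{cutoff} of scale $\ell$ and
center $y\in\Z$ is the function $\chi_y(m)$ obtained by evaluating one of these
profiles at $(m-y)/\ell$.

\begin{lemma}\label{lem:cutoff}
Let $\chi_y$ be a cutoff of scale $\ell$, and let $K_y$ be either
$b_\ell^{1/2}\chi_y$ or $\ell\,b_\ell^{-1/2}[f,\chi_y]$. Then
\begin{gather}
 \|K_yu\|\le C\|u\|_\ell,\label{eq:K}\\
 \sum_{y\in\Z}\|K_yu\|^2\le C\ell\|u\|_\ell^2,\qquad
 \sum_{y\in\Z}\|b_\ell^{-1/2}\chi_yu\|^2\le C\ell\|b_\ell^{-1/2}u\|^2,
 \label{eq:square}\\
 |\Tr K_yAK_y^*|\le C\ell\,\dbl A_\ell\quad\text{for every $A$ of finite rank}.
 \label{eq:trace}
\end{gather}
\end{lemma}

\subsection{Gluing resolvents}

\begin{lemma}\label{lem:glue}
There is an absolute constant $C_1\ge1$ with the following property.
Let $\La_1,\dots,\La_N$ be the $\ell$-cover of $\La$, and let
\[
 G=G_\La(v;E+\ii\eta),\qquad G_j=G_{\La_j}(v;E+\ii t_j\eta),\qquad 1\le t_j\le t .
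\]
Assume that $[G_j]_\ell\le Q$ for all $j$, and that $C_1|\lambda|Q\le1$.
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=*]
\item We have $[G]_\ell\le C_1tQ$ and
$[G]_{|\La|}\le C_1N^{-1}\sum_jt_j[G_j]_\ell+C_1|\lambda|tQ^2$.
\item Let $t=1$. Let $G',G_j'$ satisfy the same assumptions, with another
potential and another spectral parameter, and put $\Delta_j=[G_j-G_j']_\ell$.
Then $[G-G']_\ell\le C_1\max_j\Delta_j$ and
\[
 [G-G']_{|\La|}\le C_1N^{-1}\sum_j\Delta_j+C_1|\lambda|Q\max_j\Delta_j .
\]
\item If $t=1$ and $T\subset\La$, then
$\|b_\ell^{1/2}G\one_T\|\le C_1\max_j\|b_\ell^{1/2}G_j\one_T\|$.
\end{enumerate}
\end{lemma}

We also compare single columns. Let $m\in\La$, and suppose that a window
$\La'\subset\La$ contains all points of $\La$ within distance $\ell/8$ of $m$.
Let $\chi$ be the narrow cutoff of scale $\ell$ and center $m$.
For the same $v$ and $z$, we have
$G_\La e_m=\chi G_{\La'}e_m-\lambda G_\La[f,\chi]G_{\La'}e_m$.
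By \eqref{eq:K},
\begin{equation}\label{eq:column}
 \|G_\La e_m\|_\ell\le C(1+|\lambda|[G_\La]_\ell)\,\|G_{\La'}e_m\|_\ell .
\end{equation}

\subsection{Cauchy averages}
A \emph{Cauchy variable} $\zeta$ has density $\pi^{-1}(1+\zeta^2)^{-1}$.
Note that $\Prob(|\zeta|\le1)=1/2$.

\begin{lemma}\label{lem:cauchy}
Let $A$ be self-adjoint on $\ell^2(\La)$, let $\Gamma\ge\Gamma'>0$ be functions
on $\La$, and let $\zeta$ be a Cauchy variable. Put
$G=(A-\ii\Gamma)^{-1}$ and $G'=(A-\zeta(\Gamma-\Gamma')-\ii\Gamma')^{-1}$.
Then $\E G'=G$. For $0<p<1$ and bounded operators $K,K'$,
\[
 \E\|K(G'-G)K'^*\|_\HS^p\le
 C_p\bigl(\Tr(K\im G\,K^*)\,\Tr(K'\im G\,K'^*)\bigr)^{p/2},
\]
where $C_p$ depends only on $p$.
\end{lemma}

\section{The initial induction step}\label{sec:initial}
In this section, constants may depend on the data of Theorem~\ref{thm:main}
and on the exponent $\nu$ below. Put
\[
 s=r-d/2,\qquad\text{so that}\quad 0<s<d .
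\]
Fix $0<\kappa<\min\{1,r-d,r_0-d\}$. Almost surely,
\begin{equation}\label{eq:holder}
 D:=\sum_k|\phi(k)|\br k^\kappa<\infty,\qquad
 |V|\le D,\qquad |V(x)-V(x')|\le CD\|x-x'\|_{\T^d}^\kappa .
\end{equation}
By Khintchine's transference principle (\cite[Chapter~V]{Cas}), \eqref{eq:dc}
implies that, for every $\nu>1/d$,
\begin{equation}\label{eq:simul}
 \|m\om\|_{\T^d}\ge c|m|^{-\nu},\qquad m\in\Z\setminus\{0\}.
\end{equation}

\subsection{Independent noise in the dual potential}

\begin{lemma}\label{lem:gauss}
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=*]
\item If $x_1,\dots,x_n\in\T^d$ have distance at least $\rho\in(0,1]$ from
$x_0$, then the conditional variance of $V(x_0)$ given $V(x_1),\dots,V(x_n)$
is at least $c\rho^{2s}$.
\item Let $\nu>1/d$, let $I$ be a window and let $0<h_0\le c|I|^{-\nu s}$.
For each $x$, the restriction of $v_x$ to $I$ has the law of $v^0+h_0\xi$,
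where $\xi$ is a standard Gaussian vector in $\R^I$ and $v^0$ is independent
of $\xi$.
\end{enumerate}
\end{lemma}
\begin{proof}
For real $c_j$, put $S(k)=\sum_jc_je^{2\pi\ii k\cdot x_j}$. The variance of
$X=\sum_jc_jV(x_j)$ is $\sigma^2\sum_k\br k^{-2r}|S(k)|^2$.
Take $\varphi\in C_c^\infty((-\frac12,\frac12)^d)$ with $\varphi(o)=1$, and
regard $\varphi_\rho=\varphi(\cdot/\rho)$ as a function on $\T^d$. Its Fourier
coefficients satisfy $|\widehat\varphi_\rho(k)|\le C\rho^d(1+\rho|k|)^{-4r}$.
Hence
\[
 \sum_k\br k^{2r}|\widehat\varphi_\rho(k)|^2\le C\rho^{-2s},\qquad
 \sup_k\br k^{2r}|\widehat\varphi_\rho(k)|\le C\rho^{-2s}.
\]
In case (a), $c_0=\sum_jc_j\varphi_\rho(x_j-x_0)$. The Cauchy--Schwarz
inequality gives $c_0^2\le C\rho^{-2s}\Var X$, which is the claim.
If all the points $x_j$ are $\rho$-separated, then
\[
 \sum_jc_j^2=\sum_k\widehat\varphi_\rho(k)|S(k)|^2\le C\rho^{-2s}\Var X .
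\]
By \eqref{eq:simul}, the covariance matrix of $v_x$ on $I$ is therefore at
least $c|I|^{-2\nu s}$ times the identity. This proves (b).
\end{proof}

\subsection{The first scales}

\begin{proposition}\label{prop:initial}
Let $\alpha>0$. Almost surely, the following holds for all sufficiently large
$N$. If $|\La|=N$, $x\in\T^d$, $\im z\ge1/N$, $|\lambda|\le N^{-3}$ and
$2\le\ell\le N$, then for every marking
\[
 [G_\La(v_x;z)]_N\le N^\alpha,\qquad
 \sum_{m\in\La}\|G_\La(v_x;z)e_m\|_\ell\le N^{1+\alpha}.
\]
\end{proposition}
\begin{proof}
Translating $x$, we may take $\La=[1,N]$. By \eqref{eq:simul}, the points
$m\om$, $|m|\le N$, are $cN^{-\nu}$-separated. Among those with $m\ne0$, the
$j$-th nearest to $o$ is thus at distance at least $cj^{1/d}N^{-\nu}$.
Since $s<d$,
\[
 \sum_{0<|m|\le N}\|m\om\|_{\T^d}^{-s}\le CN^{1+s(\nu-1/d)} .
\]
Choose $\nu>1/d$ with $s(\nu-1/d)\le\alpha/4$. Fix $x$ and $E$, and let $X$ be
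the number of $m\in\La$ with $|v_x(m)-E|\le2/N$. Conditioning on the sites one
at a time and using Lemma~\ref{lem:gauss}(a), we obtain
\[
 \E\,X(X-1)\cdots(X-n+1)\le(CnN^{\alpha/4})^n,\qquad n\ge1 .
\]
So $\Prob(X>N^{\alpha/2})$ decays faster than every power of $N$.
Apply this on a grid of mesh $N^{-2/\kappa}$ in $x\in\T^d$ and $|E|\le N$.
By the Borel--Cantelli lemma and \eqref{eq:holder}, for all large $N$ and all
$x$, each interval of length $1/N$ contains at most $N^{\alpha/2}$ of the $N$
values $v_x(m)$. Consequently,
\[
 \sum_{m\in\La}|v_x(m)-z|^{-1}\le CN^{1+\alpha/2}\log N .
\]
For $\lambda=0$, both claims now follow, with room to spare, from
\eqref{eq:entries} and $\|e_m\|_\ell^2\le8$. Restoring $\lambda$ changes the
resolvent by at most $1/N$ in norm, and \eqref{eq:mono} finishes the proof.
\end{proof}

\section{Inductive hypotheses}\label{sec:hyp}

\subsection{A common choice of constants}\label{sec:constants}
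The constants are chosen in the following order.
\begin{enumerate}[label=\arabic*.,leftmargin=*]
\item Since $s<d$, there is $0<\gamma<1/200$ with $s/d<1-40\gamma$. Put
\[
 p=1-\gamma,\qquad \beta=\gamma^2/100 .
\]
\item Let $B\ge8C_1$ and $R$ be powers of $2$ such that
\begin{equation}\label{eq:R}
 R^{\beta/4}\ge2\max\{B,C_2\}.
\end{equation}
Here $C_2\ge1$ is the constant in \eqref{eq:lyapunov}, which depends only
on $p$.
\item Put $A_0=25(d+4)/\kappa$, and take $A\ge3(A_0+2)/\beta^2$ with
$2^A\ge6R$.
\item Let $C_3=C_3(A,B,R)\ge1$ be as large as required in the proof of
Proposition~\ref{prop:rough}.
\item A \emph{resolution} is a negative integer power of $2$. Let $\eta_0$ be a
resolution that is small in terms of all these constants and of the data. Put
\[
 M_0=\eta_0^{-\beta/20},\qquad M=C_3M_0,\qquad \lambda_0=\eta_0^6 .
\]
\end{enumerate}
We always assume $|\lambda|\le\lambda_0$. Thus $M\le\eta_0^{-\beta/10}$, and
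$|\lambda|M^2R$ is as small as we please. For $\eta\le\eta_0^{1/2}$, constants
are absorbed into negative powers of $\eta$ without comment.

\subsection{The induction assertions}
Let $\ell(\eta)$ and $L(\eta)$ be the largest powers of $R$ not exceeding
$\eta^{-1-\beta}$ and $\eta^{-1-10\beta}$, respectively. Put
$W(\eta)=\lceil\eta^{-1-\gamma}\rceil$. For $\eta\le\eta_0^{1/2}$,
\[
 \eta^{-1}\le\ell(\eta)\le L(\eta)\le W(\eta)\le\eta^{-2}.
\]
Let $I$ be a window or $\Z$. We say that $v$ satisfies one of the following
assertions \emph{on $I$ at resolution $\eta$} if the inequality holds for all
$E\in\R$, all markings and all windows $\La\subset I$ of the stated length.
\begin{enumerate}[label=\textup{(\arabic*)},leftmargin=*,itemsep=\smallskipamount]
\item \textbf{Rough bound.} If $|\La|\ge\ell(\eta)$, then
$[G_\La(v;E+\ii\eta)]_{\ell(\eta)}\le M$.
\item \textbf{Sparsity.} If $|\La|=W(\eta)$, then
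$\sum_{m\in\La}\|G_\La(v;E+\ii\eta)e_m\|_{\ell(\eta)}^p\le\eta^{-\gamma}|\La|$.
\item \textbf{Precise bound.} If $|\La|\ge L(\eta)$, then
$[G_\La(v;E+\ii\eta)]_{L(\eta)}\le2M_0$.
\item \textbf{Increment.} If $\eta<\eta_0$ and $|\La|\ge L(\eta)$, then
\[
 [G_\La(v;E+\ii\eta)-G_\La(v;E+2\ii\eta)]_{L(\eta)}\le\eta^\beta .
\]
\end{enumerate}

\begin{theorem}[Multiscale estimates]\label{thm:multiscale}
With probability tending to $1$ as $\eta_0\to0$, the potential $v_x$ satisfies
\textup{(1)--(4)} on $\Z$ at every resolution $\eta\le\eta_0^{1/2}$,
simultaneously for all $x\in\T^d$ and $|\lambda|\le\lambda_0$.
\end{theorem}

We first verify the assertions for $\eta_0\le\eta\le\eta_0^{1/2}$.
Apply Proposition~\ref{prop:initial} with $\alpha=\beta/100$.
With probability tending to $1$, its conclusion holds for all
$N\ge\eta_0^{-1/2}$. The choice $N=W(\eta)$ gives (2), because $y^p\le1+y$ for
$y\ge0$. The choice $N=\ell(\eta)$ and Lemma~\ref{lem:glue}(a) give
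\begin{equation}\label{eq:start}
 [G_\La(v_x;E+\ii\eta)]_{\ell(\eta)}\le C_1\eta_0^{-\beta/50}\le M_0,
 \qquad |\La|\ge\ell(\eta).
\end{equation}
This implies (1) and (3), while (4) is empty in this range.

\section{The induction step}\label{sec:step}
Until Subsection~\ref{sec:completion}, fix a resolution $\eta<\eta_0$, a
coupling $\lambda$, an energy $E$, a marking, and a window $I$ of length
$W(\eta)$. Let $h$ and $\delta$ be the smallest resolutions with
\[
 h\ge\eta^{1-20\gamma},\qquad \delta\ge\eta^{1-\gamma/2}.
\]
Then $2\eta\le\delta\le h\le\eta_0^{1/2}$ and
\begin{equation}\label{eq:lengths}
 \max\{W(h),L(\delta)\}\le\eta^{-1+\beta},\qquad \ell(\eta)\le W(\delta)\le|I| .
\end{equation}
We consider the random potential
\begin{equation}\label{eq:noise}
 v=v^0+\eta^\beta h\,\xi\quad\text{on }I,
\end{equation}
where $v^0\in\R^I$ is fixed and $\xi$ is a standard Gaussian vector.
All estimates are uniform in $v^0$, $\lambda$, $E$ and the marking.
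A quantity is \emph{negligible} if it is $O(\eta^n)$ for every $n$, uniformly
in these parameters and in $\eta_0$.

We call $v$ \emph{regular} on a window $\La\subset I$ if $|v-v^0|\le h$ on
$\La$, and (1)--(3) hold on $\La$ at all resolutions in $[2\eta,\eta_0^{1/2}]$.
We call it \emph{strongly regular} if, in addition, (1) holds on $\La$ at
resolution $\eta$. These properties depend only on the restriction of $v$ to
$\La$, and they pass to smaller windows.

Propositions~\ref{prop:rough}, \ref{prop:increment} and~\ref{prop:sparse} below
are trivial if no potential is regular on $I$. We may therefore fix one such
potential $v^*$.

\subsection{Shifting the potential}

\begin{lemma}\label{lem:few}
For each window $\La\subset I$ with $|\La|\ge\eta^{-1+\beta}$, there is a
nonrandom set $S_\La\subset\La$ with $|S_\La|\le\eta^{-34\gamma}$ and the
following property. Suppose that $v,v'$ are within $4h$ of $v^*$ on $\La$,
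agree on $S_\La$, and satisfy $\|v-v'\|_\infty\le\delta$.
Let $\eta\le\eta'\le\delta$ and $\eta^{-1+\beta}\le\ell\le|I|$. Then
$G=G_\La(v;E+\ii\eta')$ and $G'=G_\La(v';E+\ii\eta')$ satisfy
\begin{equation}\label{eq:few}
 [G'-G]_\ell\le\eta^\gamma(1+[G]_\ell).
\end{equation}
If $[G]_\ell\le M$, then also $\|Ge_m\|_\ell\le2\|G'e_m\|_\ell$ for all
$m\in\La$.
\end{lemma}
\begin{proof}
Let $(\La_j)$ be the $W(h)$-cover of $\La$. Put $G_*=G_\La(v^*;E+\ii h)$ and
$G_j=G_{\La_j}(v^*;E+\ii h)$. Define
\[
 S_\La=\bigl\{m:\ \|G_je_m\|_{\ell(h)}>\eta^{10\gamma}/h\text{ for some }j\bigr\},
 \qquad T=\La\setminus S_\La .
\]
Assertion (2) for $v^*$ at resolution $h$ gives
\[
 |S_\La|\le3|\La|h^{-\gamma}(h\eta^{-10\gamma})^p\le\eta^{-34\gamma},
\]
and also
\[
 \sum_{m\in T}\|G_je_m\|_{\ell(h)}^2
 \le(\eta^{10\gamma}/h)^{2-p}h^{-\gamma}W(h)\le2\eta^{7\gamma}h^{-2}.
\]
Since $b_{W(h)}\le2h^{-\gamma}b_{\ell(h)}$ and $[G_j]_{W(h)}\le M$,
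Lemma~\ref{lem:glue}(c) yields $\|b_{W(h)}^{1/2}G_*\one_T\|\le\rho/h$ with
$\rho=C\eta^{3\gamma}$. By \eqref{eq:mono},
\[
 \|G_*\one_T\|\le\rho/h,\qquad \|b_\ell^{1/2}G_*\one_T\|\le\rho(\ell/h)^{1/2}.
\]
The resolvent identity reads $G=G_*+GYG_*$, with $\|Y\|\le6h$. The same holds
with $G^*$ in place of $G$. Hence, by \eqref{eq:ward},
\[
 \|b_\ell^{1/2}G\one_T\|+\|b_\ell^{1/2}G^*\one_T\|
 \le C\rho\bigl(\ell(1+[G]_\ell)/\eta\bigr)^{1/2}.
\]
Now use \eqref{eq:resolvent} with $w=v'-v$, which is supported in $T$.
We obtain
\[
 [G'-G]_\ell\le C\rho^2(\delta/\eta)^2(1+[G]_\ell)\le C\eta^{5\gamma}(1+[G]_\ell).
\]
If $[G]_\ell\le M$, we also obtain
\[
 \|(G-G')e_m\|_\ell\le C\rho\,\delta(\ell M/\eta)^{1/2}\|G'e_m\|
 \le C\eta^{2\gamma}M^{1/2}\|G'e_m\|_\ell .\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:cm}
Let $S\subset I$ and $w\in\R^I$ be nonrandom, with $|S|\le\eta^{-35\gamma}$ and
$\|w\|_\infty\le\delta$. For every bounded measurable $\Phi\ge0$,
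\[
 \E\,\Phi(v+w\one_S)\le2\,\E\,\Phi(v)+\exp(-\eta^{-\gamma})\sup\Phi .
\]
\end{lemma}
\begin{proof}
The shift translates $\xi$ by a vector $y$ with
$\|y\|\le\delta|S|^{1/2}/(\eta^\beta h)\le2\eta^{2\gamma-\beta}$.
The translated Gaussian measure has density $\exp(\br{\xi,y}-\|y\|^2/2)$ with
respect to the original one. This density exceeds $2$ only on a set of
translated measure at most $\exp(-c\|y\|^{-2})$.
\end{proof}

\subsection{The rough bound}
We begin with an estimate whose failure probability is only a small constant.

\begin{lemma}\label{lem:weak}
Let $\La\subset I$, $\ell=|\La|\ge\eta^{-1+\beta}$, $\eta\le\eta'\le\delta$ and
$Q\ge2$. With an absolute constant $C$,
\[
 \Prob\bigl(v\text{ is regular on }\La,\ [G_\La(v;E+\ii\eta')]_\ell>Q\bigr)
 \le C(M_0/Q)^{1/2}+\exp(-\eta^{-\gamma}).
\]
\end{lemma}
\begin{proof}
For $t\in\R$, let $\Omega_t$ be the set of $v$ such that
\[
 \dbl{G_\La(v;E+\ii\delta)}_\ell\le6M_0,\qquad
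 [G_\La(v-t;E+\ii\eta')]_\ell>Q/2 .
\]
Suppose that $v$ belongs to the event in the lemma and that $|t|\le\delta$.
Then $v+t\one_{S_\La}\in\Omega_t$. Indeed, the first condition follows from (3)
at resolution $\delta$, \eqref{eq:lengths} and \eqref{eq:stable}. The second
follows from \eqref{eq:few}, since $v+t\one_{S_\La}-t$ agrees with $v$ on
$S_\La$. By Lemma~\ref{lem:cm}, the probability in question is at most
$2\Prob(v\in\Omega_t)+\exp(-\eta^{-\gamma})$.

Take $t=\zeta(\delta-\eta')$ with an independent Cauchy variable $\zeta$.
Then $|t|\le\delta$ with probability at least $1/2$. Fix $v$ satisfying the
first condition above. Apply Lemma~\ref{lem:cauchy} with exponent $1/2$ and
$K=K'=b_\ell^{1/2}\chi$, where $\chi$ is a wide cutoff equal to $1$ on $\La$.
By \eqref{eq:trace},
$\E_\zeta[G_\La(v-t;E+\ii\eta')]_\ell^{1/2}\le CM_0^{1/2}$.
Markov's inequality and Fubini's theorem complete the proof.
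\end{proof}

\begin{proposition}\label{prop:rough}
If $\La\subset I$ and $|\La|=\ell(\eta)$, then
\[
 \Prob\bigl(v\text{ is regular on }I,\ [G_\La(v;E+\ii\eta)]_{\ell(\eta)}>M/B\bigr)
 \le\eta^{A_0+2}.
\]
\end{proposition}
\begin{proof}
Call a pair $(k,\eta')$ \emph{admissible} if $k$ is an integer,
$\eta'\ge\eta$ is a resolution, $R^k\ge\eta^{-1+\beta}$ and
$R^k\eta'\le\eta^{-\beta}$. In that case $\eta'\le\delta$ and $R^k\le|I|$.
For $i=0,1,2$, let
\[
 P_i(k,\eta')=\max_{\La\subset I,\ |\La|=R^k}
 \Prob\bigl(v\text{ is regular on }\La,\ [G_\La(v;E+\ii\eta')]_{R^k}>M/B^i\bigr).
\]
By Lemma~\ref{lem:weak}, $P_0\le P_1\le P_2\le q$. Here $q>0$ can be made as
small as we wish, in terms of $A,B,R$, by taking $C_3$ large and $\eta_0$ small.

\emph{Two recursions.} Whenever all the pairs involved are admissible and
$n\ge1$, we claim that
\begin{align}
 P_0(k,\eta')&\le3R\,P_0(k-1,R\eta'/B)+\bigl(3R\,P_1(k-1,\eta')\bigr)^2,
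 \label{eq:rec1}\\
 P_1(k,\eta')&\le3R^nP_0(k-n,\eta')+\exp(-R^n).\label{eq:rec2}
\end{align}
For \eqref{eq:rec1}, use the $R^{k-1}$-cover of a window $\La$ of length $R^k$.
Call a member \emph{heavy} if its resolvent at $E+\ii\eta'$ has
$[\,\cdot\,]_{R^{k-1}}>M/B$. Suppose that no two heavy members are disjoint, so
that there are at most three. Suppose also that every member satisfies the
bound $M$ at $E+\ii R\eta'/B$. Apply Lemma~\ref{lem:glue}(a) with $t_j=R/B$ for
the heavy members and $t_j=1$ for the others. It gives
\[
 [G_\La(v;E+\ii\eta')]_{R^k}\le4C_1M/B+1\le M .
\]
Events attached to disjoint windows are independent, so \eqref{eq:rec1} follows.

For \eqref{eq:rec2}, use the $R^{k-n}$-cover, which has $N\in[R^n,3R^n]$
members. Suppose that, at $E+\ii\eta'$, all members satisfy the bound $M$ and at
most $N/B^2$ of them violate the bound $M/B^2$. Then Lemma~\ref{lem:glue}(a)
gives the bound $2C_1M/B^2+1\le M/B$ on $\La$. If there are more violations,
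then at least $N/(3B^2)$ of them occur on pairwise disjoint members. Together
with regularity, this has probability at most $2^Nq^{N/(3B^2)}\le e^{-N}$ for
small $q$. This proves \eqref{eq:rec2}.

\emph{Solving the recursions.} Let $k_0$ be the largest integer with
$R^{k_0}\le1/\eta$. Put
\[
 T_k=\begin{cases}R^{k\beta/(1+\beta)},&k\le k_0,\\
 (2B)^{k-k_0}T_{k_0},&k>k_0,\end{cases}
 \qquad u=u(k,\eta')=\frac{R^k\eta'}{T_k}.
\]
We show by induction on $k$ that every admissible pair satisfies
\begin{equation}\label{eq:tail0}
 P_0(k,\eta')\le u^{-A}.
\end{equation}
We may assume $u\ge1$. If $k\le k_0$, then
$\eta'\ge R^{-k/(1+\beta)}\ge2\eta$ and $R^k\ge\ell(\eta')$.
Regularity then gives $P_0(k,\eta')=0$.

Next, let $k\ge k_0$, and assume \eqref{eq:tail0} below level $k$.
If $u$ is large in terms of $A$ and $R$, choose $n\ge1$ with
$u^{1/4}/R<R^n\le u^{1/4}$. Since $u\le\eta^{-\beta}$, the pair $(k-n,\eta')$
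is admissible, and $u(k-n,\eta')\ge u^{3/4}$. As $A\ge6$, \eqref{eq:rec2} gives
\begin{equation}\label{eq:tail1}
 P_1(k,\eta')\le3u^{1/4-3A/4}+\exp(-u^{1/4}/R)\le u^{-2A/3}.
\end{equation}
For $k>k_0$, the pairs in \eqref{eq:rec1} are admissible, with
$u(k-1,R\eta'/B)=2u$ and $u(k-1,\eta')\ge u/R$. Using \eqref{eq:tail0} and
\eqref{eq:tail1} at level $k-1$, we get
\[
 P_0(k,\eta')\le3R(2u)^{-A}+9R^2(u/R)^{-4A/3}\le u^{-A}
\]
for $u\ge u_0(A,R)$. For $1\le u\le u_0$, \eqref{eq:tail0} holds as soon as
$q\le u_0^{-A}$. This is the last requirement on $C_3$, and it completes the
induction.

Finally, take $R^k=\ell(\eta)$ and $\eta'=\eta$. By \eqref{eq:R},
$T_k\le\eta^{-\beta/(1+\beta)}(R\eta^{-\beta})^{\beta/4}$, so that
$u\ge\eta^{-\beta^2/2}$. Now \eqref{eq:tail1} gives
$P_1(k,\eta)\le\eta^{A\beta^2/3}\le\eta^{A_0+2}$.
\end{proof}

\subsection{The increment}
We use McDiarmid's inequality (\cite{McD}). Suppose that a real function of $N$
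independent variables changes by at most $c_0$ when one variable is changed.
Then it deviates from its mean by more than $t$ with probability at most
$2\exp(-2t^2/(Nc_0^2))$.

\begin{proposition}\label{prop:increment}
Let $\La\subset I$ and $|\La|=L(\eta)$. The probability that $v$ is strongly
regular on $I$ and
\[
 |\La|^{-1}\bigl|\br{\psi_{\theta_1},
 (G_\La(v;E+\ii\eta)-G_\La(v;E+2\ii\eta))\psi_{\theta_2}}\bigr|>\eta^{2\beta}
\]
is negligible.
\end{proposition}
\begin{proof}
Put $y(v)=|\La|^{-1}\br{\psi_{\theta_1},G_\La(v;E+\ii\eta)\psi_{\theta_2}}$.
Write $L(\eta)=R^n\ell(\eta)$, so that
$\eta^{-9\beta}/R\le R^n\le R\eta^{-9\beta}$.
Form a tree with root $\La$, in which the children of a window $\La'$ are the
members of its $(|\La'|/R)$-cover. Stop at length $\ell(\eta)$. The tree has at
most $2(3R)^n\le\eta^{-\gamma}$ vertices, and each site lies in at most $3^n$
leaves. Let $\Omega$ be the closed set of $v$ such that
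$[G_{\La'}(v;E+\ii\eta)]_{|\La'|}\le2M$ at every vertex $\La'$.

\emph{Concentration.} Divide $\La$ into $R^n$ consecutive blocks of length
$\ell(\eta)$. Each block meets at most $2\cdot3^n$ leaves. Let $v,v'\in\Omega$
differ on $j$ blocks. Measure the difference of their resolvents at a vertex
$\La'$ in the norm $[\,\cdot\,]_{|\La'|}$. By Lemma~\ref{lem:glue}(b), it is at
most $2C_1/R$ times the sum of the differences at the children. Iterating, and
using \eqref{eq:entries} and \eqref{eq:R}, we obtain
\[
 |y(v)-y(v')|\le CM(6C_1/R)^nj\le\eta^{-\beta}R^{-n}j .
\]
So $y$ is Lipschitz on $\Omega$ for the Hamming distance on blocks. Extend its
real and imaginary parts to $\R^\La$ with the same Lipschitz constant, by
infimal convolution. Call the extension $\widetilde y$. By McDiarmid's
inequality,
\begin{equation}\label{eq:conc}
 \Prob\bigl(|\widetilde y(v)-\E\widetilde y(v)|>2\eta^{3\beta}\bigr)
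 \le4\exp(-2\eta^{-\beta}/R).
\end{equation}

\emph{Changing the energy.} Let $S$ be the union of the sets $S_{\La'}$ over all
vertices, so that $|S|\le\eta^{-35\gamma}$. Let $|t|\le\delta$, and let $v$ be
strongly regular. Since (1) holds at all energies, $v-t$ satisfies the bound $M$
at every vertex. Apply Lemma~\ref{lem:few} to the pair $v-t$, $v-t\one_S$.
We find that
\[
 v\in\Omega,\qquad v-t\one_S\in\Omega,\qquad
 |y(v-t)-y(v-t\one_S)|\le CM\eta^\gamma\le\eta^{3\beta}.
\]
By \eqref{eq:conc} and Lemma~\ref{lem:cm}, both $\widetilde y(v)$ and
$\widetilde y(v-t\one_S)$ are within $2\eta^{3\beta}$ of the same constant,
outside an event of negligible probability. Hence
\begin{equation}\label{eq:flat}
 \sup_{|t|\le\delta}
 \Prob\bigl(v\text{ is strongly regular on }I,\ |y(v-t)-y(v)|>5\eta^{3\beta}\bigr)
 \quad\text{is negligible}.
\end{equation}

By Lemma~\ref{lem:cauchy}, the quantity in the proposition equals
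$|y(v)-\E_\zeta y(v-\zeta\eta)|$. For strongly regular $v$, we have
$|y(v-t)|\le CM$ for all real $t$. Thus the range $|\zeta|\eta>\delta$
contributes at most $CM\eta/\delta\le\eta^{3\beta}$. By \eqref{eq:flat}, Fubini's
theorem and Markov's inequality, the remaining range contributes at most
$6\eta^{3\beta}$, outside an event of negligible probability.
\end{proof}

\subsection{Sparsity}
The next lemma does not involve the Gaussian noise. For a window $\La$ and
$m\in\La$, put
\[
 \Psi_m(v)=\begin{cases}
 \|G_\La(v;E+\ii\eta)e_m\|_{\ell(\eta)}^p,&\text{if }[G_\La(v;E+\ii\eta)]_{\ell(\eta)}\le2M,\\
 0,&\text{otherwise}.\end{cases}
\]

\begin{lemma}\label{lem:martingale}
For each $\La$ and $m\in\La$, there is a random vector $w\in\R^\La$ with
$\|w\|_\infty\le\delta$ and the following property. Every fixed $v$ with
$\dbl{G_\La(v;E+\ii\delta)}_{\ell(\delta)}\le3M$ satisfies
\[
 \E_w\Psi_m(v+w)\le\eta^{-4\beta}\|G_\La(v;E+\ii\delta)e_m\|_{\ell(\delta)}^p .
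\]
\end{lemma}
\begin{proof}
In this proof, $C$ depends only on $p$. In particular, it does not depend
on $R$.

\emph{The martingale.} Write $\ell(\eta)=R^n\ell(\delta)$. For $0\le k\le n$, put
\[
 \ell_k=R^k\ell(\delta),\qquad a_k=(MR\ell_k)^{-1}\le\delta .
\]
Let $\Gamma_k$ equal $a_k$ at the sites within distance $\ell_k$ of $m$, and
$\delta$ at the other sites. Put $\Gamma_{-1}\equiv\delta$ and
$\Gamma_{n+1}\equiv a_n$. These functions decrease with $k$.
With independent Cauchy variables $\zeta_0,\dots,\zeta_{n+1}$, define
\[
 w_k=-\sum_{j=0}^k\zeta_j(\Gamma_{j-1}-\Gamma_j),\qquad
 G_k=(H_\La(v+w_k)-E-\ii\Gamma_k)^{-1},\qquad -1\le k\le n+1 .
\]
By Lemma~\ref{lem:cauchy}, $(G_k)$ is a martingale. It starts at
$G_{-1}=G_\La(v;E+\ii\delta)$, and $\dbl{G_{-1}}_{\ell_k}\le3M$ for all $k$.

For $0\le k\le n$, let $\chi_k$ be the wide cutoff of scale $\ell_k$ and
center $m$. Put $K_k=b_{\ell_k}^{1/2}\chi_k$ and
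\[
 q_k=\|K_kG_ke_m\|,\qquad U_k=\Tr(K_k\im G_k\,K_k^*),\qquad
 J_k=\br{e_m,\im G_k\,e_m}.
\]
Our Lyapunov function is $\cL_k=q_k^p+(U_kJ_k)^{p/2}$.

\emph{Three deterministic bounds.} We claim that, for all values of the
$\zeta_j$,
\begin{align}
 J_k&\le Ca_kq_k^2,&&0\le k\le n,\label{eq:det1}\\
 \|K_{k+1}G_ke_m\|&\le Cq_k,&&0\le k<n,\label{eq:det2}\\
 \widetilde U_k:=\Tr(K_{k+1}\im G_k\,K_{k+1}^*)&\le CU_k+C/a_k,&&0\le k<n.
 \label{eq:det3}
\end{align}
Both $w_k$ and $\Gamma_k-\delta$ vanish where $\chi_k\ne1$. Therefore
\begin{equation}\label{eq:outside}
 G_k=\chi_kG_k+G_{-1}(1-\chi_k)-\lambda G_{-1}[f,\chi_k]G_k .
\end{equation}
Let $u=G_ke_m$. By \eqref{eq:outside} and \eqref{eq:K},
\begin{equation}\label{eq:inside}
 \|(1-\chi_k)u\|_{\ell_k}\le C|\lambda|M\|u\|_{\ell_k},
 \qquad\text{and hence}\qquad \|u\|_{\ell_k}\le2q_k .
\end{equation}
Using \eqref{eq:local} for $\chi_ku$ and \eqref{eq:mono} for $(1-\chi_k)u$, we
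get $\|u\|_{\ell_{k+1}}\le C(1+|\lambda|MR^{1/2})q_k$.
This proves \eqref{eq:det2}.

Let $\chi$ be the narrow cutoff of scale $\ell_k$ and center $m$. Pair the
equation $(H_\La(v+w_k)-E-\ii\Gamma_k)u=e_m$ with $(1-\chi)u$ and take imaginary
parts. By \eqref{eq:K},
\[
 \br{u,(1-\chi)\Gamma_ku}\le|\lambda|\,|\br{u,[f,\chi]u}|
 \le C|\lambda|\ell_k^{-1}\|u\|_{\ell_k}^2 .
\]
Also $\br{u,\chi\Gamma_ku}\le a_k\|u\|^2$ and $|\lambda|/\ell_k\le a_k$.
Since $J_k=\br{u,\Gamma_ku}$, this proves \eqref{eq:det1}.

For \eqref{eq:det3}, put $Z=G_k\Gamma_k^{1/2}$, so that $\im G_k=ZZ^*$.
Put $K=\ell_kb_{\ell_k}^{-1/2}[f,\chi_k]$. Multiply \eqref{eq:outside} on the
right by $\Gamma_k^{1/2}$, and on the left by $K$ or by $K_{k+1}$.
Estimate the first term by \eqref{eq:K} and \eqref{eq:local}, and the second by
\eqref{eq:trace}. For the third, use \eqref{eq:K}, \eqref{eq:mono} and
$[G_{-1}]_{\ell_k}\le3M$. The result is
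\begin{align*}
 \|KZ\|_\HS&\le CU_k^{1/2}+C(M\ell_k)^{1/2}+C|\lambda|M\|KZ\|_\HS,\\
 \|K_{k+1}Z\|_\HS&\le CU_k^{1/2}+C(MR\ell_k)^{1/2}+C|\lambda|MR^{1/2}\|KZ\|_\HS .
\end{align*}
Absorbing the last term in the first line and substituting into the second
proves \eqref{eq:det3}.

\emph{One step.} Let $\E_k$ be the conditional expectation given
$\zeta_0,\dots,\zeta_k$, where $0\le k<n$. We have $\E_kU_{k+1}=\widetilde U_k$
and $\E_kJ_{k+1}=J_k$. The Cauchy--Schwarz and Jensen inequalities give
\[
 \E_k(U_{k+1}J_{k+1})^{p/2}\le(\widetilde U_kJ_k)^{p/2}.
\]
Apply Lemma~\ref{lem:cauchy} with $K_{k+1}$ and the projection onto $e_m$.
Together with \eqref{eq:det2}, it gives
\[
 \E_kq_{k+1}^p\le Cq_k^p+C(\widetilde U_kJ_k)^{p/2}.
\]
By \eqref{eq:det1} and \eqref{eq:det3},
$\widetilde U_kJ_k\le CU_kJ_k+Cq_k^2$. Thus there is $C_2=C_2(p)$ such that
\begin{equation}\label{eq:lyapunov}
 \E_k\cL_{k+1}\le C_2\cL_k .
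\end{equation}

\emph{The first and last steps.} Put $q=\|G_{-1}e_m\|_{\ell_0}$. Then
$\br{e_m,\im G_{-1}e_m}\le\delta q^2$, and
$\Tr(K_0\im G_{-1}K_0^*)\le CM\ell_0$ by \eqref{eq:trace}.
The argument just given yields
\[
 \E\cL_0\le C(M\ell_0\delta)^{1/2}q^p\le\eta^{-\beta}q^p .
\]
Next, let $u=G_{n+1}e_m$. By Lemma~\ref{lem:cauchy} and \eqref{eq:det1},
\[
 \E_n\|K_nu\|^p\le C\cL_n,\qquad \E_n\|u\|^2=J_n/a_n\le Cq_n^2 .
\]
Let $G=G_\La(v+w_{n+1};E+\ii\eta)$, and suppose that $[G]_{\ell_n}\le2M$.
The identity $(1-\chi_n)Ge_m=-\lambda G[f,\chi_n]Ge_m$ gives
$\|Ge_m\|_{\ell_n}\le2\|K_nGe_m\|$, as in \eqref{eq:inside}.
Since $Ge_m=u+\ii(\eta-a_n)Gu$ and $a_n\le\eta$, \eqref{eq:ward} gives
\[
 \|Ge_m\|_{\ell_n}\le2\|K_nu\|+C(M\ell_n\eta)^{1/2}\|u\| .
\]
Altogether, $\E\Psi_m(v+w_{n+1})\le\eta^{-2\beta}C_2^nq^p$.

Let $w$ have the law of $w_{n+1}$ conditioned on $|\zeta_j|\le1$ for all $j$.
This law does not depend on $v$, and $\|w\|_\infty\le\delta$.
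The conditioning multiplies the bound by at most $2^{n+2}$.
Since $R^n\le1/\eta$, \eqref{eq:R} gives $(2C_2)^n\le\eta^{-\beta}$, and the
lemma follows.
\end{proof}

\begin{proposition}\label{prop:sparse}
The probability that $v$ is strongly regular on $I$ and
\[
 \sum_{m\in I}\|G_I(v;E+\ii\eta)e_m\|_{\ell(\eta)}^p>\tfrac12\eta^{-\gamma}|I|
\]
is negligible.
\end{proposition}
\begin{proof}
Let $\La$ be a member of the $W(\delta)$-cover of $I$. Put
\[
 X_\La=\one\{v\text{ is strongly regular on }\La\}
 \sum_{m\in\La}\|G_\La(v;E+\ii\eta)e_m\|_{\ell(\eta)}^p,\qquad
 \overline X=\eta^{-6\beta}\delta^{-\gamma}W(\delta).
\]

\emph{A pointwise bound.} For strongly regular $v$, the resolvent identity,
\eqref{eq:mono} and \eqref{eq:ward} give
\[
 \|G_\La(v;E+\ii\eta)e_m\|_{\ell(\eta)}\le
 \Bigl(\sqrt{\ell(\eta)/\ell(\delta)}+\delta\sqrt{M\ell(\eta)/\eta}\Bigr)
 \|G_\La(v;E+\ii\delta)e_m\|_{\ell(\delta)} .
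\]
The factor in parentheses is at most $\eta^{-\beta}\delta/\eta$.
By (2) at resolution $\delta$, we get $X_\La\le(\delta/\eta)\overline X$.

\emph{The mean.} Let $\Omega$ be the set of $v'\in\R^\La$ such that
\[
 \dbl{G_\La(v';E+\ii\delta)}_{\ell(\delta)}\le3M,\qquad
 \sum_{m\in\La}\|G_\La(v';E+\ii\delta)e_m\|_{\ell(\delta)}^p
 \le\eta^{-\beta}\delta^{-\gamma}W(\delta).
\]
Fix $m\in\La$ and $w$ with $\|w\|_\infty\le\delta$. Let $v$ be strongly regular
on $\La$, and put $v'=v-w\one_{S_\La}$. Then $v'\in\Omega$ by \eqref{eq:stable}.
Since $v'+w$ agrees with $v$ on $S_\La$, Lemma~\ref{lem:few} gives
\[
 \|G_\La(v;E+\ii\eta)e_m\|_{\ell(\eta)}^p\le2\,\one_\Omega(v')\Psi_m(v'+w).
\]
We have $\Psi_m\le\eta^{-2}$. By Lemma~\ref{lem:cm}, the contribution of $m$ to
$\E X_\La$ is at most $4\,\E[\one_\Omega(v)\Psi_m(v+w)]$ plus a negligible term.
Average over the vector $w$ of Lemma~\ref{lem:martingale}, and then sum over
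$m$. This gives
\[
 \E X_\La\le4\eta^{-5\beta}\delta^{-\gamma}W(\delta)+1\le\overline X .
\]

\emph{Summation.} The cover has $N\ge\frac12(\delta/\eta)^{1+\gamma}$ members.
Within each of its three classes, the variables $X_\La$ are independent.
Since $e^y\le1+2y$ on $[0,1]$, the two bounds above give
\[
 \E\exp\bigl(\eta X_\La/(\delta\overline X)\bigr)\le\exp(2\eta/\delta).
\]
So the sum over a class exceeds $3N\overline X$ with probability at most
$\exp(-N\eta/\delta)$, which is negligible. If this happens for no class and $v$
is strongly regular on $I$, then \eqref{eq:column} gives
\[
 \sum_{m\in I}\|G_I(v;E+\ii\eta)e_m\|_{\ell(\eta)}^p
 \le CN\overline X\le C\eta^{-6\beta}\delta^{-\gamma}|I| .
\]
Finally, $\delta^{-\gamma}\le\eta^{-\gamma+\gamma^2/2}=\eta^{-\gamma+50\beta}$.
\end{proof}

\subsection{Completion of the induction}\label{sec:completion}

\begin{proof}[Proof of Theorem~\ref{thm:multiscale}]
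For $\eta\le\eta_0$, let $\mathcal G_\eta$ be the event that $D\le1/\eta_0$ and
that (1)--(4) hold on $\Z$ for all $v_x$, all $|\lambda|\le\lambda_0$ and all
resolutions in $[\eta,\eta_0^{1/2}]$. By Section~\ref{sec:hyp},
$\Prob(\mathcal G_{\eta_0})\to1$. It suffices to prove
\begin{equation}\label{eq:loss}
 \Prob(\mathcal G_{2\eta}\setminus\mathcal G_\eta)\le\eta,\qquad\eta<\eta_0 .
\end{equation}

If $|E|>\eta^{-2}$, the resolvents have norm at most $2\eta^2$ on
$\mathcal G_{2\eta}$, and the assertions are trivial. In the remaining set of
parameters $(x,\lambda,E,\theta_1,\theta_2)$, choose a grid of mesh
$\eta^{20/\kappa}$ with at most $\eta^{-A_0}$ points. Let $I=[1,W(\eta)]$.

At each grid point, apply Lemma~\ref{lem:gauss}(b) with $h_0=\eta^\beta h$ and
$\nu=(1-40\gamma)/s>1/d$. This is allowed because
$|I|^{-\nu s}\ge\frac12\eta^{1-39\gamma}$. Conditionally on $v^0$, the potential
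has the form \eqref{eq:noise}, and $|v-v^0|\le h$ fails with negligible
probability. The other conditions in the definition of regularity hold on
$\mathcal G_{2\eta}$. We use Proposition~\ref{prop:rough} with
$\La=[1,\ell(\eta)]$, Proposition~\ref{prop:increment} with $\La=[1,L(\eta)]$,
and Proposition~\ref{prop:sparse}. The union of their exceptional events over
the grid has probability at most $\eta$. We work on $\mathcal G_{2\eta}$ outside
this union.

By \eqref{eq:holder}, moving the parameters to the nearest grid point changes
the resolvents by at most $\eta^{16}$ in norm. The same holds for the vectors
$\one_I\psi_{\theta_1}$ and $\one_I\psi_{\theta_2}$. The weights $b_\ell$ with
$\ell\le|I|$ change by a factor $1+O(\eta^{18})$. Also, translating a window
amounts to translating $x$.

Proposition~\ref{prop:rough} therefore gives
$[G_\La(v_x;E+\ii\eta)]_{\ell(\eta)}\le2M/B$ for all parameters and all windows
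of length $\ell(\eta)$. By Lemma~\ref{lem:glue}(a), longer windows satisfy the
bound $2C_1M/B\le M$. This is (1), so the other two propositions apply.

Proposition~\ref{prop:sparse} gives (2). Proposition~\ref{prop:increment} and
\eqref{eq:entries} give (4) with the bound $16\eta^{2\beta}$ for windows of
length $L(\eta)$. Lemma~\ref{lem:glue}(b) extends it to longer windows with the
bound $16C_1\eta^{2\beta}\le\eta^\beta$. Finally, add the increments (4) at the
resolutions $\eta'\in[\eta,\eta_0)$ to \eqref{eq:start} at $\eta_0$.
By \eqref{eq:mono},
\[
 [G_\La(v_x;E+\ii\eta)]_{L(\eta)}\le M_0+\sum_{\eta'<\eta_0}(\eta')^\beta\le2M_0 .
\]
This is (3), and \eqref{eq:loss} is proved.
\end{proof}

\section{Delocalization}\label{sec:deloc}

\subsection{The Green's function at every phase}
By Theorem~\ref{thm:multiscale}, almost surely there is an $\eta_0$ for which
its conclusion holds. Fix such a hopping and such an $\eta_0$. Put
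$\eps_1=1/\lambda_0$, and let $|\eps|\ge\eps_1$. Write
$\mathcal R_\theta(z)=(\lambda\cH(\theta)-z)^{-1}$, and let $|A|_\infty$ be the
supremum of the absolute values of the entries of a matrix $A$.

\begin{lemma}\label{lem:green}
For all $\theta,E\in\R$ and all resolutions $\eta<\eta_0$,
\[
 |\mathcal R_\theta(E+\ii\eta)|_\infty\le16M_0,\qquad
 |\mathcal R_\theta(E+\ii\eta)-\mathcal R_\theta(E+2\ii\eta)|_\infty\le16\eta^\beta .
\]
\end{lemma}
\begin{proof}
As $\La$ increases to $\Z$, $G_\La(v_x;z)$ converges strongly to
$(H(v_x)-z)^{-1}$. So (3) and (4) hold for the resolvent on $\Z$.
Let $L=L(\eta)$, and let $J_1,J_2\subset\T$ be the arcs of radius $1/L$ centered
at $\theta_1,\theta_2$. Since $b_L\ge L/4$ on these arcs,
$\|\one_{J_1}A\one_{J_2}\|\le4[A]_L$ for every bounded $A$.

Under \eqref{eq:duality}, $\one_{J}$ corresponds to multiplication by
$\one_J(\theta+n\cdot\om)$. Cover $\T$ by finitely many arcs of radius $1/L$.
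For almost every $\theta$, we obtain
\begin{equation}\label{eq:ae}
 |\mathcal R_\theta(E+\ii\eta)|_\infty\le8M_0,\qquad
 |\mathcal R_\theta(E+\ii\eta)-\mathcal R_\theta(E+2\ii\eta)|_\infty\le4\eta^\beta
\end{equation}
for all $\eta$ and all rational $E$, and hence for all $E$.

Now let $\theta$ be arbitrary, and approach it from the right through such
phases. The operators converge strongly to the operator with sampling function
$f_+(t)=f(t+0)$. Hence its resolvent $\mathcal R^+_\theta$ satisfies
\eqref{eq:ae}. The potential $Y(n)=(f-f_+)(\theta+n\cdot\om)$ satisfies
$\sum_n|Y(n)|\le\TV(f)\le1$, so $|AYA'|_\infty\le|A|_\infty|A'|_\infty$.
We also have $16|\lambda|M_0\le1$ and
\[
 \mathcal R_\theta=\mathcal R_\theta^+-\lambda\mathcal R_\theta^+Y\mathcal R_\theta .
\]
This gives the first bound. Subtracting the identities at $E+\ii\eta$ and
$E+2\ii\eta$ gives the second.
\end{proof}

\subsection{Absolute continuity and the transition}

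\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $\theta$ and a site $n$. Let $F(z)$ be the diagonal entry of
$\mathcal R_\theta(z)$ at $n$. By Lemma~\ref{lem:green}, as $\eta\to0$ through
the resolutions, $F(\cdot+\ii\eta)$ converges uniformly on $\R$ to a function
$F_0$ with $|F_0|\le16M_0$. The error is $O(\eta^\beta)$.

The measures $\pi^{-1}\im F(E+\ii\eta)\,dE$ converge weakly to the spectral
measure of $\lambda\cH(\theta)$ at $n$. That measure therefore has the density
$\pi^{-1}\im F_0$. This holds at every site, so the spectrum is purely
absolutely continuous.

Since $|F'(E+\ii\eta)|\le\eta^{-2}$, every resolution $\eta<\eta_0$ gives
\[
 |F_0(E)-F_0(E')|\le C\eta^\beta+\eta^{-2}|E-E'| .
\]
Optimizing in $\eta$ shows that $F_0$ is H\"older continuous with exponent
$\beta/(2+\beta)$, which depends only on $d$ and $r$. None of the bounds depends
on $n$ or $\theta$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:transition}]
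A bounded function satisfying \eqref{eq:monotone} has bounded variation, so
Theorem~\ref{thm:main} provides $\eps_1$. Choose
$d<\tau<r'<\min\{r,r_0\}$. By the Borel--Cantelli lemma,
$\sup_k\br k^{r'}|\phi(k)|<\infty$ almost surely. By \eqref{eq:dc},
Theorem~\ref{thm:csw} applies and provides $\eps_0$.
\end{proof}

\appendix

\section{Weights and cutoffs}\label{app:weights}
Write $\Delta=\Delta(\theta,\theta')=1+\ell\|\theta-\theta'\|_\T$.
For a fixed smooth compactly supported profile, summation by parts shows that
the corresponding cutoff of scale $\ell$ satisfies
\begin{equation}\label{eq:chihat}
 |\widehat\chi_y(\theta-\theta')|\le C\ell\Delta^{-10}.
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:local}]
Write $u=\chi u$, where $\chi$ has scale $\ell$ and a profile equal to $1$ on
$[-5,5]$. By \eqref{eq:chihat} and the Cauchy--Schwarz inequality,
$|\widehat u|^2\le C|\widehat u|^2*k_\ell$. Evaluating at the marks bounds
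$\widehat u(\theta_1)$ and $\widehat u(\theta_2)$.

Next, $k_L*k_\ell\le Ck_\ell$. For $\|\theta\|_\T\le1/\ell$, this follows from
$k_\ell\le\ell$ and $\int k_L\le2$. For other $\theta$, one of the two arguments
in the convolution has distance at least $\|\theta\|_\T/2$ from $0$.
The corresponding kernel is at most $4/(\ell\|\theta\|_\T^2)$, and the other has
integral at most $2$. Integrating the bound on $|\widehat u|^2$ against $b_L$
now proves \eqref{eq:local}.

The first inequality in \eqref{eq:entries} follows by applying \eqref{eq:local}
on each side of $A$. For the second, note that $A$ has the integral kernel
$\br{\psi_\theta,A\psi_{\theta'}}$. Bound $\|b_\ell^{1/2}Ab_\ell^{1/2}\|$ by the
Hilbert--Schmidt norm, and use $\int b_\ell\le8$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:cutoff}]
Write $b=b_\ell$. The triangle inequality gives
$b(\theta)\le\Delta^2b(\theta')$. On the shorter arc from $\theta$ to $\theta'$,
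we have $k_\ell(\theta-\cdot)\ge\ell\Delta^{-2}$. Hence, at points of continuity
of $f$,
\[
 |f(\theta)-f(\theta')|\le\ell^{-1}\Delta^2b(\theta).
\]
The kernel of $[f,\chi_y]$ is $(f(\theta)-f(\theta'))\widehat\chi_y(\theta-\theta')$.
By \eqref{eq:chihat}, both choices of $K_y$ therefore satisfy
\begin{equation}\label{eq:kernel}
 |K_y(\theta,\theta')|\le C\ell\Delta^{-8}b(\theta)^{1/2}
 \le C\ell\Delta^{-7}b(\theta')^{1/2}
\end{equation}
almost everywhere. Schur's test gives \eqref{eq:K}.

We have $K_y(\theta,\theta')=e^{2\pi\ii y(\theta-\theta')}K_0(\theta,\theta')$.
Parseval's identity in $y$ gives
\[
 \sum_y\|K_yu\|^2=\iint|K_0(\theta,\theta')|^2|\widehat u(\theta')|^2\,d\theta\,d\theta'
 \le C\ell\|u\|_\ell^2 .
\]
The same computation with $1/b$ in place of $b$ completes the proof of
\eqref{eq:square}.

Finally, $\Tr K_yAK_y^*=\int\br{u_\theta,Au_\theta}\,d\theta$, where
$\widehat u_\theta=\overline{K_y(\theta,\cdot)}$. Let $b'$ be the weight
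belonging to the marking $(\theta,\theta)$. Then
$b'(\theta')\ge\ell\Delta^{-2}$, and \eqref{eq:kernel} gives
$\|(b')^{-1/2}u_\theta\|^2\le Cb(\theta)$. Thus
$|\br{u_\theta,Au_\theta}|\le C\ell\,\dbl A_\ell\,b(\theta)$.
Integration proves \eqref{eq:trace}.
\end{proof}

\section{Gluing and averaging of resolvents}\label{app:resolvent}

\begin{proof}[Proof of Lemma~\ref{lem:glue}]
Write $b=b_\ell$ and $L=|\La|$. Let $\chi_y$, $y\in\Z$, be the narrow cutoffs of
scale $\ell$, multiplied by a common factor so that $\sum_y\chi_y^2=1$.
This factor is comparable to $\ell^{-1/2}$.
For each $y$ such that the support of $\chi_y$ meets $\La$, choose a member
$\La_j$ containing the intersection, and write $G_{(y)}=G_j$ and $t_{(y)}=t_j$.
Each member is chosen at most $2\ell$ times. Summing over these $y$, put
\begin{gather*}
 P=\sum_y\chi_yG_{(y)}\chi_y,\qquad
 \cC=-\lambda\sum_y\chi_yG_{(y)}[f,\chi_y],\\
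 \cE=\sum_y\ii(t_{(y)}-1)\eta\,\chi_yG_{(y)}\chi_y .
\end{gather*}
Commuting $H(v)$ through $\chi_y$ in the product $P(H_\La(v)-E-\ii\eta)$ gives
\begin{equation}\label{eq:parametrix}
 G=P-\cC G-\cE G .
\end{equation}
By \eqref{eq:square} and the Cauchy--Schwarz inequality in $y$,
\begin{equation}\label{eq:fine}
 [P]_\ell\le C\max_j[G_j]_\ell,\qquad
 \|b^{1/2}\cC b^{-1/2}\|\le C|\lambda|\max_j[G_j]_\ell .
\end{equation}
By \eqref{eq:local} and \eqref{eq:K},
$\|\chi_yu\|_L\le C\ell^{-1/2}\|u\|_\ell$. The triangle inequality then gives
\begin{equation}\label{eq:coarse}
 [P]_L\le CN^{-1}\sum_j[G_j]_\ell .
\end{equation}
Since $\sum_y\chi_y^2=1$, we have
$\|\cE^*u\|^2\le\sum_y(t_{(y)}\eta)^2\|G_{(y)}^*\chi_yu\|^2$.
Apply \eqref{eq:ward} to each term. Then use either \eqref{eq:square} or the
bound on $\|\chi_yu\|_L$. This gives, respectively,
\[
 \|b^{1/2}\cE\|^2\le C\eta\ell\,tQ,\qquad
 \|b_L^{1/2}\cE\|^2\le C\eta\ell\sum_jt_j[G_j]_\ell .
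\]

(a) Put $\overline Q=N^{-1}\sum_jt_j[G_j]_\ell$. Insert these estimates into
\eqref{eq:parametrix}, and use \eqref{eq:ward} for $G$.
Since $[\cC G]_L\le[\cC G]_\ell$, we obtain
\begin{align*}
 [G]_\ell&\le CQ+C|\lambda|Q[G]_\ell+C(tQ[G]_\ell)^{1/2},\\
 [G]_L&\le C\overline Q+C|\lambda|Q[G]_\ell+C(\overline Q\,[G]_L)^{1/2}.
\end{align*}
For $C_1$ large, these inequalities imply (a).

(b) Now $\cE=0$, and
\[
 G-G'=(P-P')-\cC(G-G')-(\cC-\cC')G' .
\]
The operators $P$ and $\cC$ are linear in $(G_j)$. So \eqref{eq:fine} and
\eqref{eq:coarse} hold for $P-P'$ and $\cC-\cC'$, with $\Delta_j$ in place of
$[G_j]_\ell$. Also $[G']_\ell\le CQ$. Taking first the norm $[\,\cdot\,]_\ell$
and then the norm $[\,\cdot\,]_L$ proves (b).

(c) By \eqref{eq:parametrix} and \eqref{eq:fine},
$\|b^{1/2}G\one_T\|\le2\|b^{1/2}P\one_T\|$. Since $\chi_y$ commutes with
$\one_T$, the claim follows from \eqref{eq:square} and the Cauchy--Schwarz
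inequality in $y$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:cauchy}]
As a function of $\zeta$, the matrix $G'$ is bounded and holomorphic in the
closed upper half-plane. It has positive imaginary part there, and it equals $G$
at $\zeta=\ii$. Poisson's formula gives $\E G'=G$.

For $0\ne u\in\ell^2(\La)$, put $F(\zeta)=\br{u,G'u}-\re\br{u,Gu}$.
Then $\re(-\ii F)^p\ge\cos(\pi p/2)|F|^p$. Poisson's formula for $(-\ii F)^p$
gives
\[
 \E|\br{u,(G'-G)u}|^p\le C_p\br{u,\im G\,u}^p .
\]
Polarize, and then optimize over the rescalings $(u,u')\mapsto(tu,u'/t)$.
This yields
\[
 \E|\br{u,(G'-G)u'}|^p\le C_p\bigl(\br{u,\im G\,u}\br{u',\im G\,u'}\bigr)^{p/2}.
\]
Average over independent centered complex Gaussian vectors $u,u'$ with
covariances $\one_\La K^*K\one_\La$ and $\one_\La K'^*K'\one_\La$.
The moments of the norm of a Gaussian vector in a Hilbert space are comparable,
with constants independent of the dimension. So the left side becomes at least
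$c_p\E\|K(G'-G)K'^*\|_\HS^p$. Jensen's inequality on the right side completes
the proof.
\end{proof}

\end{document}
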